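# Undecidability with one weight function: Markov decision processes, variance, and linear-constraint loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the threshold problem for the variance-penalized expected total weight of a finite Markov decision process (MDP) with integer weights is undecidable. The same construction proves undecidability for termination probabilities and termination times of one-counter MDPs, energy objectives, cost problems, conditional value-at-risk, and partial and conditional expectations. The latter problems were known to be Positivity-hard, and their decidability was open. Weights in $\{-1,0,1\}$ and at most two states with a choice suffice. The construction also shows that termination of single-path linear-constraint loops over the integers is undecidable. For non-negative weights, we prove that the variance-penalized and mean–variance problems are NEXPTIME-complete.

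## 1. Introduction

An MDP has finitely many states and actions, rational transition probabilities, and an integer weight for each state–action pair. Schedulers may use history and randomization. A *choice state* is a state with more than one action. For a run that reaches a terminal state, $X$ denotes its total weight.

The *variance-penalized expectation* (VPE) is $\mathbb E X-\lambda\operatorname{Var}X$. The *mean–variance problem* asks, given rationals $\eta,\nu$, whether some scheduler has $\mathbb EX\ge\eta$ and $\operatorname{Var}X\le\nu$.

As in [18], a *one-counter MDP* is an MDP with weights in $\{-1,0,1\}$. It *terminates* when the accumulated weight becomes negative. The *energy objective* is the complementary event.

### Previous results

**Variance.** For non-negative weights, Piribauer, Sankur and Baier [19] proved that the VPE threshold problem is EXPTIME-hard and in NEXPTIME. They left open its exact complexity, the case of integer weights, and the mean–variance problem. For finite horizons, Mannor and Tsitsiklis [14] proved the mean–variance problem NP-hard and left open whether it has a pseudo-polynomial algorithm.

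**Integer weights.** Almost-sure termination of one-counter MDPs is decidable in polynomial time [6], and the optimal termination probability can be approximated [5]. Comparing it exactly with a rational has been open since [6]. Piribauer and Baier [18] proved that this problem, and threshold problems for the other quantities in (a)–(e) below, are at least as hard as the Positivity problem for linear recurrences. Undecidability was known for recursive MDPs [9] and for several weight functions [20]. The authors of [18] remark that they know no natural undecidable problem for finite MDPs with one weight function and one objective.

**Loops.** A *linear-constraint loop* is a finite conjunction of non-strict rational linear inequalities in variables $z,z'$. It *terminates* over a domain if there is no infinite sequence over that domain whose consecutive pairs satisfy the inequalities. For deterministic affine updates, termination is decidable over $\mathbb R$, $\mathbb Q$ and $\mathbb Z$ [22, 4, 11]. For general loops over $\mathbb R$, decidability was recently proved by Karimov, Ouaknine and Worrell [12]. Over $\mathbb Z$, Ben-Amram, Genaim and Masud [3] proved undecidability when one irrational coefficient is allowed. The case of rational coefficients remained open; see [7].

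### New results

**Theorem 1.** Fix a relation in $\{<,\le,=,\ge,>\}$. For each quantity below, it is undecidable whether it stands in that relation to a given rational.

- (a) The maximal or minimal termination probability of a one-counter MDP, and hence the optimal probability of an energy objective.
- (b) The maximal or minimal value of $\Pr(X<0)$ (the cost problem).
- (c) The maximal or minimal expected termination time of a one-counter MDP that terminates almost surely under all schedulers.
- (d) The maximal conditional value-at-risk at level $1/2$, that is, the mean of the lower half of the distribution of $X$.
- (e) The maximal partial expectation $\mathbb E[X\mathbf 1_{\rm goal}]$ and the maximal conditional expectation $\mathbb E[X\mid{\rm goal}]$.
- (f) The minimal variance, and the maximal VPE for any fixed rational $\lambda>0$.

The mean–variance problem is also undecidable. All of this holds for weights in $\{-1,0,1\}$, with one choice state in (a)–(d) and two otherwise, each having two actions. Moreover, the maximal termination probability can be transcendental.

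**Theorem 2.** Termination of linear-constraint loops over $\mathbb Z$ is undecidable, and so is the existence of a cycle. Termination from a given initial state is undecidable over each of $\mathbb Z$, $\mathbb Q$ and $\mathbb R$.

**Theorem 3.** Consider MDPs with non-negative weights, written in binary, in which every scheduler reaches the goal almost surely. The following problems are NEXPTIME-complete:

- whether the maximal VPE is at least a given rational, for any fixed rational $\lambda>0$;
- whether the minimal variance is at most a given rational;
- the mean–variance problem.

For acyclic MDPs with weights in $\{0,1\}$, all three are NP-hard. So the finite-horizon problem of [14] has no pseudo-polynomial algorithm unless P = NP.

### Method

Value iteration can simulate piecewise linear dynamics if numbers are stored relative to a common offset. Offsets were used in this way by Balaji et al. [2], and differences of values encode linear recurrences in [1, 18]. The obstacle to undecidability is that each nonlinear step increases the offset. The optimal value then depends on the whole computation, and there is no evident rational to compare it with.

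We arrange that the increases telescope. Each simulated instruction contributes its own discount factor minus the discount factor of the next instruction. The total is therefore known in advance, and we perturb it only if the machine halts.

### Notation

Write $a^+=\max(a,0)$, entrywise for vectors, and $x^{(i)}$ for the $i$th coordinate of $x$. The norm $\|\cdot\|$ is the maximal absolute row sum. Thus it is the maximum norm on columns and the $\ell_1$ norm on rows.

A *rectified system* of dimension $d$ with $k\ge1$ rectifiers consists of rational matrices $A,B,C,\ell$ of sizes $d\times d$, $d\times k$, $k\times d$ and $1\times d$. Its update, cost and discounted cost are
$$F(x)=Ax+B(Cx)^+,\qquad \gamma(x)=\mathbf 1^\top(Cx)^++\ell x,\qquad \Gamma_\beta(x)=\sum_{t\ge0}\beta^t\gamma(F^tx).$$

## 2. A computation with predictable cost

It is undecidable whether a deterministic two-counter machine halts when started with both counters zero [16].

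**Proposition 4.** From such a machine one can compute an integer $K\ge1$ with the following property. Given a rational $\beta\in(0,\frac14]$ and $\varepsilon\in\{-1,0,1\}$, one can compute a rectified system with $k=1$ and $\ell=0$, and a rational vector $x_0$, satisfying the statements below. Here $x_t=F^tx_0$, $y_t=(Cx_t)^+$ and $\theta=\frac12+\beta$.

1. We have $\|A\|,\|B\|\le2$ and $\|C\|\le K$, and $C$ is integral. For all $t$, we have $\|x_t\|\le2$, $y_t\le2$, $x_t^{(1)}=1$ and $x_t^{(2)}\in\{0,1\}$.
2. If the machine does not halt, then $\Gamma_\beta(x_0)=\theta$, and $\min(y_t,x_t^{(2)})=0$ for all $t$.
3. If it halts, then $\Gamma_\beta(x_0)=\theta+\varepsilon\omega$ for a transcendental $\omega>0$, and $\min(y_t,x_t^{(2)})\ge\frac14$ for some $t$.

The applications rely on $K$ being independent of $\beta$.

*Proof.* **Step 1: an increasing integer orbit.** We use Conway's encoding [8] with an extra growth factor. Assign distinct primes $p_q\ge5$ to the states $q$ of the machine. Put $m=6\prod_qp_q$ and $P=2m+1$.

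Define $g$ on positive integers as follows. Suppose $n$ is divisible by exactly one $p_q$, and $q$ is not the halting state. Read the exponents of $2$ and $3$ in $n$ as counter values. If the machine then moves to $q'$ and changes the counters by $i,j\in\{-1,0,1\}$, put
$$g(n)=P\,2^i3^j\,(p_{q'}/p_q)\,n.$$
In all other cases put $g(n)=Pn$. Then $g(n)$ is an integer, $g(n)\ge2n$, and $g(n)/n$ depends only on $n\bmod m$.

Let $n_0$ be the prime of the initial state, and let $n_{j+1}=g(n_j)$. Let $\chi(n)=1$ if the prime of the halting state divides $n$, and $\chi(n)=0$ otherwise.

Since $P$ is coprime to $m$, the orbit $(n_j)$ follows the machine. If the machine does not halt, then $\chi(n_j)=0$ for all $j$. If it halts after $j_0$ steps, then $\chi(n_j)=1$ exactly for $j\ge j_0$, and $n_{j+1}=Pn_j$ for those $j$.

**Step 2: a scalar recurrence.** For $n\ge n_0$, put $\Delta(n)=g(n)-n\ge5$ and
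$$u_n=4^{-\Delta(n)},\qquad w_n=(1-\varepsilon\chi(n))\,\beta^{2\Delta(n)},$$
$$\phi_n=\frac12+\frac{2\beta u_n-\theta w_n}{1-2\beta},\qquad \psi_n=2(1-\phi_n-u_n).$$
Since $\beta\le\frac14$, $u_n\le4^{-5}$ and $0\le w_n\le2\cdot4^{-10}$, we have
$$\tfrac14\le\phi_n\le\tfrac12+u_n,\qquad 0<\psi_n\le\tfrac32 .$$
Substitution gives
$$\phi_n+\beta\psi_n=\theta(1-w_n).\tag{1}$$

For $i\ge0$ and $n=n_0+i$, set
$$H_{2i}=2-\phi_n,\qquad H_{2i+1}=2(1-\phi_n+u_n).$$
Every $H_t$ is at least $1$. Consider the recurrence
$$a_0=1,\qquad y_t=(2a_t-H_t)^+,\qquad a_{t+1}=2(a_t-y_t).\tag{2}$$

We claim that $a_{2i}=4^{-(n^*-n)}$, where $n=n_0+i$ and $n^*$ is the least orbit point that is at least $n$. This holds for $i=0$. The induction has two cases.

- If $n$ is not on the orbit, then $a_{2i}\le\frac14$. Hence $y_{2i}=y_{2i+1}=0$ and $a_{2i+2}=4a_{2i}$.
- If $n$ is on the orbit, then $a_{2i}=1$. We obtain in turn $y_{2i}=\phi_n$, $a_{2i+1}=2(1-\phi_n)$, $y_{2i+1}=\psi_n$, and $a_{2i+2}=4u_n=4^{-(g(n)-(n+1))}$.

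This proves the claim and shows that $0\le a_t,y_t\le\frac32$. By (1),
$$\sum_{t\ge0}\beta^ty_t=\theta\sum_{j\ge0}\beta^{2(n_j-n_0)}(1-w_{n_j})=\theta+\varepsilon\theta\sum_{j\ge0}\chi(n_j)\beta^{2(n_{j+1}-n_0)},$$
because the terms $\beta^{2(n_j-n_0)}-\beta^{2(n_{j+1}-n_0)}$ telescope.

The last sum is zero if the machine does not halt. Otherwise it is a positive rational multiple of $\sum_{i\ge1}z^{P^i}$, where $z=\beta^{2n_{j_0}}$. By Mahler's theorem [13], this series is transcendental for every integer $P\ge2$ and every algebraic $z$ with $0<|z|<1$.

**Step 3: generating $H_t$ linearly.** The difference $\Delta(n+m)-\Delta(n)$ is a positive integer that depends only on $n\bmod m$. So on each residue class of $t$ modulo $2m$, the sequence $H_t$ is a sum of three geometric sequences: a constant, a multiple of $u_n$, and a multiple of $w_n$. Their ratios are rationals in $(0,1]$, and their terms lie in $[-2,2]$.

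Extend each of these by zero to the other residue classes. Then $H$ is a sum of $6m$ sequences, each satisfying a recurrence $z_{t+2m}=cz_t$ with a constant $c\in(0,1]$. The sequence $\chi(n_0+\lfloor t/2\rfloor)$ satisfies such a recurrence too.

Let $x_t$ consist of the constant $1$, the number $a_t$, and the windows $(z_t,\dots,z_{t+2m-1})$ of these $6m+1$ sequences. Order the coordinates so that $x_t^{(1)}=1$ and $x_t^{(2)}=\chi(n_0+\lfloor t/2\rfloor)$.

Recurrence (2) and the window shifts form a rectified system with $Cx_t=2a_t-H_t$. It satisfies statement 1 with $K=6m+2$. The assertions about $\min(y_t,x_t^{(2)})$ follow from the two cases in Step 2. ∎

## 3. From rectified systems to MDPs

For an unweighted MDP, let
$$(\mathcal Bv)(s)=\max_\alpha\sum_{s'}\Pr(s'\mid s,\alpha)\,v(s')$$
be its Bellman operator. Then $(\mathcal B^tv)(s)$ is the maximal expected value of $v$ after exactly $t$ steps from $s$. The operator commutes with adding constants and with multiplying by positive scalars.

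For a rectified system, put
$$\kappa=\frac1{\|\ell\|+k+1},\qquad \Lambda=\max(1,\|C\|)\,(\|A\|+\|B\|).$$
Note that $\|F(x)\|\le\Lambda\|x\|$.

Take states $o$, $(i,\pm)$ for $1\le i\le d$, and $\hat\jmath$ for $1\le j\le k$. Encode $x\in\mathbb R^d$ by the function
$$[x](o)=0,\qquad [x](i,\pm)=\pm x^{(i)},\qquad [x](\hat\jmath)=(C_jx)^+,$$
where $C_j$ is the $j$th row of $C$.

**Lemma 5.** Given a rational $\rho>0$ with $\rho\Lambda\le\kappa$, one can construct in polynomial time an MDP $\mathcal N$ on these states such that, for all real $x$ and all $\zeta\in(0,1)$,
$$\sum_{t\ge0}\zeta^t(\mathcal B^t[x])(o)=\frac{\kappa\zeta}{1-\zeta}\,\Gamma_{\zeta\rho}(x).\tag{3}$$
Only the states $\hat\jmath$ are choice states, and each has two actions.

*Proof.* Let $e$ be zero, a signed unit row vector, or a row of $C$. Put
$$p=\kappa\ell+\rho eA,\qquad q=\kappa\mathbf 1^\top+\rho eB.$$
Since $\rho(\|eA\|+\|eB\|)\le\kappa$, we have $q\ge0$ and $\|p\|+\|q\|\le1$.

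Let the action $\alpha_e$ move to $(i,\pm)$ with probability $(\pm p_i)^+$, to $\hat\jmath$ with probability $q_j$, and to $o$ otherwise. The expectation of $[x]$ after this action is
$$px+q(Cx)^+=\kappa\gamma(x)+\rho\,eF(x).$$

Give $o$ the action $\alpha_0$. Give $(i,\pm)$ the action $\alpha_{\pm e_i}$, where $e_i$ is the $i$th unit row vector. Give $\hat\jmath$ the actions $\alpha_0$ and $\alpha_{C_j}$. Then
$$\mathcal B[x]=\kappa\gamma(x)\mathbf 1+\rho[F(x)].$$
Hence $(\mathcal B^t[x])(o)=\kappa\sum_{i<t}\rho^i\gamma(F^ix)$. Summing over $t$ gives (3). All series converge absolutely, since $\rho\Lambda\le\frac12$. ∎

## 4. Proof of Theorem 1

### The common construction

Apply Proposition 4 with $\beta=1/(32K)$ and $\varepsilon=\pm1$. Here $\kappa=\frac12$ and $\Lambda\le4K$, so Lemma 5 applies with $\rho=4\beta$. Let $\mathcal N$ be the resulting MDP. The function
$$f=\tfrac12+\tfrac14[x_0]$$
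takes rational values in $[0,1]$.

Let $\mu_0,\mu_1$ be symmetric distributions on $\{-7,\dots,7\}$, to be specified below. The weighted MDP $\mathcal M$ has three phases.

1. Toss a fair coin until the first tail, and add weight $8$ for each head. Let $T$ be the number of heads.
2. Enter $\mathcal N$ at $o$. Before each step, toss a fair coin. On heads, perform a step of $\mathcal N$ with weight $-8$. On tails, leave this phase. Let $N$ be the number of steps performed and $s_N$ the last state.
3. Add a weight $Y$ drawn from $f(s_N)\mu_1+(1-f(s_N))\mu_0$, and reach the goal.

Random weights are implemented with intermediate states. Large weights are split into unit steps of the same sign. The only choice state is that of $\mathcal N$.

Every scheduler reaches the goal almost surely, and
$$X=8(T-N)+Y.$$
Under every scheduler, $T$ and $N$ are independent and $\Pr(T=t)=\Pr(N=t)=2^{-t-1}$. Thus $\Pr(T-N=j)=2^{-|j|}/3$.

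For a scheduler $\sigma$, put
$$J(\sigma)=\mathbb E^\sigma[\mathbf 1_{T=N}\,f(s_N)].$$
Conditioned on $T=N=t$, phase 2 is a $t$-step run of $\mathcal N$. The scheduler knows $T$, so it can optimize separately for each $t$. The maximum $J^*$ of $J$ is therefore attained, and (3) with $\zeta=\frac14$ gives
$$J^*=\sum_{t\ge0}4^{-t-1}(\mathcal B^tf)(o)=\frac16+\frac{\Gamma_\beta(x_0)}{96}.$$

Put $\vartheta=\frac16+\frac\theta{96}$. If the machine does not halt, then $J^*=\vartheta$. If it halts, then $J^*-\vartheta$ is transcendental and has sign $\varepsilon$. As we may choose $\varepsilon$, each of the five comparisons of $J^*$ with $\vartheta$ is undecidable.

To transfer this to other objectives, let $\varphi:\mathbb Z\to\mathbb Q$ be affine on the positive integers and on the negative integers. For $j\ne0$, the mean of $\varphi(8j+Y)$ is the same under $\mu_0$ and $\mu_1$. Hence
$$\mathbb E^\sigma\varphi(X)=c_\varphi+d_\varphi J(\sigma),\qquad d_\varphi=\int\varphi\,d\mu_1-\int\varphi\,d\mu_0,\tag{4}$$
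where
$$c_\varphi=\sum_{j\in\mathbb Z}\frac{2^{-|j|}}3\int\varphi(8j+y)\,d\mu_0(y)$$
is a computable rational.

If $d_\varphi>0$, then $c_\varphi+d_\varphi J^*$ is the maximum of (4). If $d_\varphi<0$, it is the minimum. Exchanging $\mu_0$ and $\mu_1$ reverses the sign of $d_\varphi$. So whenever $d_\varphi\ne0$, all five comparisons are undecidable for both the maximum and the minimum.

### Parts (a)–(e)

Let $\mu_0$ be concentrated at $0$ and $\mu_1$ be uniform on $\{\pm1\}$, exchanged when necessary.

**(a), (b).** Some prefix has negative weight exactly when $N>T$, or when $N=T$ and $Y=-1$. This is also the event $X<0$. Apply (4) with $\varphi(z)=\mathbf 1_{z<0}$, for which $|d_\varphi|=\frac12$. A halting machine gives a transcendental optimal probability.

**(c).** After the goal, add one step of weight $0$ followed by a loop of weight $-1$. Implement all actions of $\mathcal N$ with the same number of unit steps, and likewise all outcomes of phase 3. The termination time is then
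$$\tau_0(T,N)+(X+2)\mathbf 1_{X\ge0},$$
where $\tau_0$ is the time of termination or of reaching the goal, whichever comes first.

The function $\tau_0$ is affine on each of $\{N\le T\}$ and $\{N>T\}$. Its mean is therefore a computable rational, independent of the scheduler. Apply (4) with $\varphi(z)=(z+2)\mathbf 1_{z\ge0}$, for which $|d_\varphi|=\frac12$.

**(d).** Under every scheduler, both $\Pr(X<0)$ and $\Pr(X>0)$ are at most $\frac13+\frac16$. So $0$ is a median, and the conditional value-at-risk is $2\,\mathbb E\min(X,0)$. Apply (4) with $\varphi(z)=2\min(z,0)$, for which $|d_\varphi|=1$.

**(e).** After phase 3, add a choice between the goal and a terminal failure state. The maximal partial expectation is
$$\max_\sigma\mathbb E^\sigma X^+=c+J^*/2$$
for a computable rational $c$.

For the conditional expectation, add an initial fair coin toss. On heads, run the MDP just described. On tails, reach the goal with a bounded random integer weight of mean $-(c+\vartheta/2)$. The maximal partial expectation is now $(J^*-\vartheta)/4$, and the goal always has probability at least $\frac12$. So the maximal conditional expectation is negative, zero or positive exactly when $J^*-\vartheta$ is.

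### Part (f) and the mean–variance problem

Let $\mu_1$ be uniform on $\{\pm5\}$ and $\mu_0$ be uniform on $\{\pm1,\pm7\}$. Both have second moment $25$. Their mean absolute values are $5$ and $4$.

Now $X$ is odd. Using $\mathbb E(T-N)^2=4$ and $\mathbb E|T-N|=\frac43$, we find that under every scheduler
$$\mathbb EX=\mathbb E\operatorname{sgn}X=0,\qquad \mathbb EX^2=281,\qquad \mathbb E|X|=12+J(\sigma).$$

After phase 3, add a choice of a final weight $U\in\{-1,1\}$. The new total weight is $Z=X+U$. Let $p=\Pr(U=\operatorname{sgn}X)$. Since $|X|\ge1$ and $\mathbb E\operatorname{sgn}X=0$,
$$\mathbb E[XU]\ge-\mathbb E|X|+2p,\qquad (\mathbb EU)^2\le|\mathbb EU|\le2p.$$
Therefore $\mathbb EZ\le2p$ and
$$\operatorname{Var}Z=282+2\,\mathbb E[XU]-(\mathbb EU)^2\ge258-2J(\sigma)+2p.$$

A scheduler that maximizes $J$ and chooses $U=-\operatorname{sgn}X$ has mean $0$ and variance $258-2J^*$. It follows that:

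- the minimal variance is $258-2J^*$;
- for $\lambda\ge1$, the maximal VPE is $-\lambda(258-2J^*)$;
- mean at least $0$ and variance at most $258-2\vartheta$ are achievable exactly when $J^*\ge\vartheta$.

For $\lambda<1$, multiply all weights by an integer $j\ge1/\lambda$ and split them into unit steps again. The VPE with parameter $\lambda$ becomes $j$ times the original VPE with parameter $j\lambda$. ∎

## 5. Proof of Theorem 2

Linear inequalities can express $y\ge(Cx)^+$, but not $y=(Cx)^+$. We force equality by giving the loop a budget that exactly covers the correct computation.

Apply Proposition 4 with $\beta=1/(90K)$; we choose $\varepsilon$ later. Denote its orbit by $\bar x_t,\bar y_t$, and put
$$\bar r_t=\sum_{i\ge0}\beta^i\bar y_{t+i}.$$
Then $0\le\bar r_t\le3$, $\bar r_0=\Gamma_\beta(\bar x_0)$, and $\bar r_{t+1}=(\bar r_t-\bar y_t)/\beta$.

**Lemma 6.** Let $x_t$ be real vectors and $y_t,r_t,h_t,k_t$ be non-negative reals, for $t\ge0$. Put
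$$e_t=\|x_t-\bar x_t\|+k_t,\qquad \eta_t=|y_t-\bar y_t|.$$
Suppose that $e_0=0$, that $r_0\le\bar r_0$, and that for all $t$,
$$y_t\ge(Cx_t)^+,\qquad h_t\le e_t+\eta_t,\qquad k_{t+1}\le k_t+4h_t,$$
$$\|x_{t+1}-Ax_t-By_t\|\le8h_t+2k_t,\qquad r_{t+1}\le(r_t-y_t)/\beta+k_t.$$
Then $r_t=\bar r_t$ and $x_t=\bar x_t$ for all $t$.

*Proof.* Since $\|A\|,\|B\|\le2$,
$$e_{t+1}\le3e_t+2\eta_t+12h_t\le15(e_t+\eta_t).$$
Also $y_t-\bar y_t\ge-Ke_t$, which implies $y_t-\bar y_t\ge\eta_t-2Ke_t$. So the deficit $R_t=\bar r_t-r_t$ satisfies
$$R_{t+1}\ge90K\,(R_t+\eta_t-3Ke_t).$$

We prove $R_t\ge6Ke_t$ by induction. It holds for $t=0$. If it holds for $t$, then
$$R_{t+1}\ge90K(R_t/2+\eta_t)\ge90K(e_t+\eta_t)\ge6Ke_{t+1}.$$
The first of these inequalities also gives $R_{t+1}\ge2R_t\ge0$. As $R_t\le3$ for all $t$, every $R_t$ is zero. Hence every $e_t$ is zero. ∎

Let $D\ge1$ be a common denominator of $\theta$ and the entries of $A,B,\bar x_0$. Recall that $C$ and $1/\beta$ are integral. So if $\bar r_0=\theta$, then $D^{t+1}(\bar x_t,\bar y_t,\bar r_t)$ is integral for every $t$.

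### A given initial state

Take $\varepsilon=1$, so that $\bar r_0\ge\theta$. Consider the loop
$$y\ge0,\quad y\ge Cx,\quad r\ge0,\quad x'=D(Ax+By),\quad r'=D(r-y)/\beta,$$
started at the integer point $D(\bar x_0,\bar y_0,\theta)$.

If the machine does not halt, then $D^{t+1}(\bar x_t,\bar y_t,\bar r_t)$ is an infinite integer run.

Conversely, take any infinite real run and divide its $t$th state by $D^{t+1}$. Lemma 6 with $h_t=k_t=0$ gives $\theta=\bar r_0$, so the machine does not halt. This proves the claim for all three domains.

### All integer initial states

Take $\varepsilon=0$, so that $\bar r_0=\theta$ whether or not the machine halts. We add five scalar variables. A start signal $s$ consumes a token $k$. A halting signal $h$ permits a reset and refills the token. The variables $b$ and $M$ force infinitely many alternations between rest and activity.

The loop is
$$\begin{aligned}
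&\text{(L1)}&&\|x\|\le2x^{(1)},\qquad (Cx)^+\le y\le2x^{(1)},\qquad 0\le r\le3x^{(1)},\\
&\text{(L2)}&&0\le h\le\min(y,x^{(2)}),\\
&\text{(L3)}&&0\le Ds\le k\le D,\qquad k'\le k-Ds+4h,\\
&\text{(L4)}&&\|x'-D(Ax+By+s\bar x_0)\|\le8Dh,\\
&\text{(L5)}&&r'\le D\big((r-y)/\beta+s\theta\big),\\
&\text{(L6)}&&0\le b\le M,\qquad M'=M,\qquad b'=b+1-2x^{(1)}.
\end{aligned}$$
Each line is a conjunction of non-strict rational linear inequalities. Call a state *resting* if $x^{(1)}=0$. By (L1) and (L2), a resting state has $x=0$ and $y=r=h=0$.

**If the machine halts, there is an integer cycle.** Choose $t^*$ with $\min(\bar y_{t^*},\bar x^{(2)}_{t^*})\ge\frac14$. Begin in a resting state with $k=D$ and $s=1$. Then pass through the states
$$(x,y,r)=D^{t+1}(\bar x_t,\bar y_t,\bar r_t),\qquad k=s=0\qquad(0\le t\le t^*).$$
Use $h=0$ for $t<t^*$, and use $h=\min(y,x^{(2)})\ge D^{t^*+1}/4$ for $t=t^*$.

In the last of these states,
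$$\|D(Ax+By)\|\le2D^{t^*+2}\le8Dh\qquad\text{and}\qquad 4h\ge D.$$
So the loop can move to a resting state with $k=D$.

The first step raised $b$ by $1$, and every later step lowered it by at least $1$. Resting steps with $s=0$ and $k=D$ now raise $b$ by one each, until it returns to its original value. If the initial $b$, and then $M$, are chosen large enough, this is a cycle.

**If the machine does not halt, there is no infinite integer run.** Suppose there is one. The variable $x^{(1)}$ is a non-negative integer, and $b$ is bounded. By (L6), resting and non-resting states both occur infinitely often. So some step leads from a resting state to a non-resting one.

In that step, (L4) forces $s\ne0$. By (L3) and integrality, $s=1$ and $k=D$. The next state therefore has
$$x=D\bar x_0,\qquad r\le D\theta,\qquad k=0.$$
Call this time $0$, and divide the variables at each time $t\ge0$ by $D^{t+1}$.

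We check the hypotheses of Lemma 6. Since $\min(\bar y_t,\bar x_t^{(2)})=0$, constraint (L2) gives $h_t\le e_t+\eta_t$. The other inequalities follow from (L1) and (L3)–(L5), using $0\le s_t\le k_t$, $\|\bar x_0\|\le2$ and $\theta\le1$.

The lemma gives $x_t^{(1)}=1$ for all $t$. The run thus never rests again, which is a contradiction.

Hence the loop has an infinite integer run if and only if it has an integer cycle, if and only if the machine halts. ∎

## 6. Proof of Theorem 3

The lower bound uses the identity $\operatorname{Var}X=\min_c\mathbb E(X-c)^2$. The digits of $c$ encode a witness. A rectified system reads these digits, checks the witness, and accumulates a cost that cancels the term $c^2$. Related ideas appear in Matsui's hardness proof for multiplicative programming [15] and in Yarotsky's approximation of the square function [23].

### 6.1 Reading a witness from a real number

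Fix a language in NEXPTIME. The standard reduction from Turing machines to Post's correspondence problem [21] also applies to nondeterministic machines. In polynomial time, it maps an input to a list of pairs of words over $\{1,2\}$. A negative input gives no solution. A positive input gives a solution whose length is polynomial in the input length and the running time.

Encode a nonempty sequence of indices $i_1,\dots,i_r\ge1$ by the word
$$+^{i_1}-\ \cdots\ +^{i_r}-\,-$$
over the letters $\pm1$. These codes form a prefix-free set, and each begins with $+1$. Let $l$ be an exponential bound, computable in polynomial time, on the length of a solution code for positive inputs.

For an index sequence, let $v,v'$ be the base-3 values of the two concatenations, as in [17]. The sequence is a solution exactly when $v=v'$. Appending a pair changes the vector $(1,v,v',v^2,vv',v'^2)$ linearly.

Combine these linear maps with a finite automaton that parses codes, and divide the transition matrices by a large enough integer $Q$. In polynomial time we obtain matrices $M_{+},M_{-}$ of norm at most $1$, a $0/1$ vector $z_0$, and a row vector $\pi$, such that
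$$\pi M_{b_{t-1}}\cdots M_{b_0}z_0=\begin{cases}Q^{-t}\big(1-(v-v')^2\big)&\text{if }b_0\dots b_{t-1}\text{ is a code},\\0&\text{otherwise.}\end{cases}\tag{5}$$

Let $L$ be a parameter. Define a rectified system on vectors $x=(1,\xi,b,z)$, where constants are multiples of the first coordinate. Its rectifiers are
$$g_\pm=(2\xi\pm\tfrac12)^+,\qquad h_\pm=(z\pm b\mathbf 1)^+.$$
Its update and cost are
$$b'=2g_+-2g_--1,\qquad \xi'=L(\xi-b'),\qquad z'=\sum_\pm M_\pm\Big(h_\pm-\frac{1\pm b}2\mathbf 1\Big),$$
$$\gamma(x)=(g_++g_--2\xi-1)+\mathbf 1^\top(h_++h_--z-\mathbf 1)+\pi z.$$

Choose an integer $K_1$ of polynomial bit size such that, for all $L\ge1$,
$$\Lambda\le K_1L,\qquad |\gamma(x)|\le K_1\|x\|,\qquad 1/\kappa\le K_1.$$
Set $L=4K_1^2$ and $\beta=L^{-2}$. Write $x(\xi)=(1,\xi,1,z_0)$ and $G(\xi)=\Gamma_\beta(x(\xi))$.

**Lemma 7.** For a negative input, $G(\xi)\le\xi^2$ for all real $\xi$. For a positive input, $G(\xi)\ge\xi^2+(\beta/Q)^l$ for some $\xi$ with $|\xi|\le2$.

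*Proof.* The definitions give three facts.

- If $b=\pm1$ and $\|z\|\le1$, then $z'=M_bz$ and the second summand of $\gamma$ is zero.
- If $|\xi|\ge\frac14$, then $b'=\operatorname{sgn}\xi$ and the first summand is $2|\xi|-1=\xi^2-\beta\xi'^2$.
- If $|\xi|<\frac14$, then the first summand is $-\frac12$.

Let $x_t=(1,\xi_t,b_t,z_t)$ be the orbit of $x(\xi)$. If $|\xi_i|\ge\frac14$ for all $i<t$, then
$$\sum_{i<t}\beta^i\gamma(x_i)=\xi^2-\beta^t\xi_t^2+\sum_{i<t}\beta^i\pi z_i.\tag{6}$$

For a negative input, (5) is never positive, so (6) is at most $\xi^2$. This settles the case where $|\xi_t|\ge\frac14$ for all $t$. Otherwise, take the first $t$ with $|\xi_t|<\frac14$. Then $\|x_t\|=1$ and $\gamma(x_t)\le-\frac12$. The later terms sum to at most
$$\beta^t\sum_{j\ge1}\beta^jK_1(K_1L)^j\le\beta^t\cdot\frac{2K_1^2}L=\frac{\beta^t}2.$$
So again $G(\xi)\le\xi^2$.

For a positive input, extend a solution code of length at most $l$ to an infinite word $b_0b_1\dots$, and put $\xi=\sum_{j\ge0}b_{j+1}L^{-j}$. By induction, the system reads exactly this word, and $\frac12\le|\xi_t|\le2$ throughout. Exactly one prefix is a code, so (5) and (6) give the claim. ∎

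### 6.2 The MDP

Apply Lemma 5 with $\rho=2\beta$. This is allowed because $\rho\Lambda\le1/(2K_1)\le\kappa$. The resulting MDP $\mathcal N$ satisfies
$$\sum_{t\ge0}2^{-t}(\mathcal B^t[x(\xi)])(o)=\kappa\,G(\xi).\tag{7}$$

Choose a power of two $n$ such that, with $\delta=\kappa/(64n)$,
$$2^{-n}<\delta^2(\beta/Q)^l.\tag{8}$$
A value polynomial in $l$ and the input length suffices. In particular, $n$ has polynomial bit size.

Fix a rational $\tau\in[0,1]$. We prove hardness of minimizing $\operatorname{Var}X-\tau\,\mathbb EX$.

For $|\alpha|+2|\mu|\le\frac12$, there is a random variable $Y\in\{-1,0,1\}$ with
$$\mathbb EY=\mu,\qquad \mathbb EY^2=\tfrac12-\alpha+\tau\mu.$$
The *lottery* $(\alpha,\mu)$ adds weight $Y+1$ and reaches the goal. The *level* of an accumulated weight $w$ is $n-1-w/8$.

The MDP has four parts.

- **Start.** With probability $\frac12$, add $8(n-1)$ and play the lottery $(0,0)$. Otherwise, for each $0\le i<\log_2n$, add $0$ or $8\cdot2^i$ according to a fair coin. Then enter $\mathcal N$ at $o$. The entry level is uniform on $\{0,\dots,n-1\}$.
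- **Continue.** Every action of $\mathcal N$ has weight $8$. With probability $\frac12$ it moves as in $\mathcal N$. With probability $\frac12$ it moves to the exit.
- **Exit.** For each $0\le i<\log_2n$, the scheduler adds $0$ or $8\cdot2^i$. The lottery $(0,0)$ follows. A similar device appears in [10].
- **Stop.** For each state $s$ of $\mathcal N$, the value $[x(\xi)](s)$ is the maximum of at most two functions $p+p'\xi$ with $|p|,|p'|\le2$. For each of them, $s$ has an action playing the lottery $(\frac14+\frac{\delta p}{32},\frac{p'}{64})$.

The MDP has polynomial size and non-negative weights. Every scheduler reaches the goal almost surely.

Put $\tilde X=X-(8n-7)$. If the lottery is played at level $j$, then $\tilde X=Y-8j$. We have
$$\inf_\sigma\big(\operatorname{Var}\tilde X-\tau\,\mathbb E\tilde X\big)=\inf_{c\in\mathbb R}\Phi(c),\qquad \Phi(c)=\inf_\sigma\mathbb E\big[(\tilde X-c)^2-\tau\tilde X\big].$$

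**Case $|c|>2$.** The first branch of the start has conditional expectation $\frac12+c^2$. On the other branch, the integrand is always at least $-|c|-\frac14$. Hence $\Phi(c)>1$.

**Case $|c|\le2$.** Define the payoff $u_c(z)=\frac12-z^2+(\tau+2c)z$, so that
$$\Phi(c)=\tfrac12+c^2-\sup_\sigma\mathbb E\,u_c(\tilde X).$$
At level $0$, the lottery $(\alpha,\mu)$ has expected payoff $\alpha+2c\mu$. At any other level, $|\tilde X|\ge7$ and the payoff is negative.

The exit therefore has optimal payoff $0$ from every level in $\{0,\dots,n-1\}$. At level $0$, the best stop action in state $s$ has payoff
$$f_c(s)=\tfrac14+\tfrac{\delta}{32}[x(c/\delta)](s)\in[\tfrac1{16},\tfrac12].$$
So it is optimal to stop at level $0$ and to continue at positive levels. By induction, the optimal payoff from $s$ at level $t\in\{0,\dots,n-1\}$ is $2^{-t}(\mathcal B^tf_c)(s)$. Thus
$$\sup_\sigma\mathbb E\,u_c(\tilde X)=\frac1{2n}\sum_{t<n}2^{-t}(\mathcal B^tf_c)(o).$$

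Put $\nu=\frac12-\frac1{4n}$ and $\xi=c/\delta$. Extending the sum to infinity and using (7), we obtain
$$\Phi(c)=\nu+\delta^2\big(\xi^2-G(\xi)\big)+\mathrm{err}(c),$$
where the added tail satisfies
$$\frac{2^{-n}}{16n}\le\mathrm{err}(c)=\frac1{2n}\sum_{t\ge n}2^{-t}(\mathcal B^tf_c)(o)\le2^{-n}.$$

By Lemma 7 and (8), $\inf_c\Phi(c)>\nu$ for negative inputs and $\inf_c\Phi(c)<\nu$ for positive inputs.

Taking $\tau=0$ proves hardness for minimal variance, and for the mean–variance problem with $\eta=0$. Taking $\tau=1/\lambda$ proves it for the VPE with $\lambda\ge1$ and threshold $8n-7-\lambda\nu$. Smaller $\lambda$ are handled by scaling the weights as in Section 4.

If we start from a language in NP, then $l$ and $n$ are polynomial. Record the level in the states of $\mathcal N$, delete the continue actions at level $0$, and split all weights into unit steps. The analysis is unchanged, and the MDP is acyclic with weights in $\{0,1\}$. This proves the NP-hardness claim.

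### 6.3 Upper bounds

Membership in NEXPTIME for the VPE is proved in [19]. It remains to treat the mean–variance problem, since minimal variance is its special case $\eta=0$. We use the following facts from [19, Sections 2.2, 3 and 4.3].

- The achievable pairs $(\mathbb EX,\mathbb EX^2)$ form a convex set. Each is achieved by a randomized scheduler that depends only on the state and the accumulated weight.
- A memoryless scheduler of least variance among the expectation-maximal schedulers is computable in polynomial time. The same holds for the expectation-minimal schedulers.
- One can compute in polynomial time a bound $U$ on the first two moments from all states. One can also compute $\delta_0>0$ such that any action that is not expectation-minimal raises the expectation by at least $\delta_0$.

The set of achievable pairs is also compact. Indeed, the schedulers in the first fact form a compact product of simplices. Both moments are continuous on it, because the run length has uniformly exponential tails.

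Let $\mu^*$ be the maximal expectation. If $\eta>\mu^*$, the answer is no. If $\eta=\mu^*$, the second fact decides the problem.

Otherwise, take a scheduler $\sigma$ of least variance subject to $\mathbb EX\ge\eta$, and let $\mu$ be its mean. It also minimizes $\mathbb E(X-\mu)^2$ under this constraint. The constraint is strictly feasible, so there is a Lagrange multiplier. Comparison with an expectation-maximal scheduler bounds this multiplier by $2U/(\mu^*-\eta)$. Hence $\sigma$ minimizes $\mathbb E(X-c)^2$ among all schedulers, for some
$$c\le c_0:=U+U/(\mu^*-\eta).$$

After any $\sigma$-path of weight $w$, the remaining weight $X'$ must therefore minimize $2(w-c)\,\mathbb EX'+\mathbb EX'^2$. For $w>c_0+U/\delta_0$, this permits only expectation-minimal actions. Beyond that weight, replace $\sigma$ by the memoryless scheduler of least variance among the expectation-minimal ones. This preserves the mean and does not increase the variance.

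For schedulers with this fixed tail, both moments are linear functions of the expected state–weight–action frequencies below the weight bound. These frequencies form a polytope with a description of exponential size. The variance is concave on it. Its minimum subject to $\mathbb EX\ge\eta$ is thus attained at a vertex of the constrained polytope, which can be guessed and checked in exponential time. ∎

## 7. What remains open

Theorem 1 concerns exact comparison, so it is consistent with approximation algorithms such as [5]. It does not settle the Positivity problem, because recurrence (2) is nonlinear. We also do not settle one-counter MDPs with a single control state and arbitrary integer updates (solvency games), or termination of linear-constraint loops from all initial states over $\mathbb Q$.

## References

1. S. Akshay, T. Antonopoulos, J. Ouaknine, J. Worrell. Reachability problems for Markov chains. *Information Processing Letters* 115, 2015.
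2. N. Balaji, S. Kiefer, P. Novotný, G. A. Pérez, M. Shirmohammadi. On the complexity of value iteration. ICALP 2019.
3. A. M. Ben-Amram, S. Genaim, A. N. Masud. On the termination of integer loops. *ACM TOPLAS* 34, 2012.
4. M. Braverman. Termination of integer linear programs. CAV 2006.
5. T. Brázdil, V. Brožek, K. Etessami, A. Kučera. Approximating the termination value of one-counter MDPs and stochastic games. ICALP 2011.
6. T. Brázdil, V. Brožek, K. Etessami, A. Kučera, D. Wojtczak. One-counter Markov decision processes. SODA 2010.
7. M. Carelli. Loop termination and generalized Collatz sequences. ICALP 2026. arXiv:2605.15094.
8. J. H. Conway. Unpredictable iterations. Proceedings of the Number Theory Conference, Boulder, 1972.
9. K. Etessami, M. Yannakakis. Recursive Markov decision processes and recursive stochastic games. *Journal of the ACM* 62, 2015.
10. C. Haase, S. Kiefer. The odds of staying on budget. ICALP 2015.
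11. M. Hosseini, J. Ouaknine, J. Worrell. Termination of linear loops over the integers. ICALP 2019.
12. T. Karimov, J. Ouaknine, J. Worrell. Termination is decidable for linear constraint loops over the reals. arXiv:2612.11770, 2026.
13. K. Mahler. Arithmetische Eigenschaften der Lösungen einer Klasse von Funktionalgleichungen. *Mathematische Annalen* 101, 1929.
14. S. Mannor, J. N. Tsitsiklis. Mean-variance optimization in Markov decision processes. ICML 2011. arXiv:1104.5601.
15. T. Matsui. NP-hardness of linear multiplicative programming and related problems. *Journal of Global Optimization* 9, 1996.
16. M. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.
17. M. S. Paterson. Unsolvability in 3×3 matrices. *Studies in Applied Mathematics* 49, 1970.
18. J. Piribauer, C. Baier. Positivity-hardness results on Markov decision processes. *TheoretiCS* 3, 2024. arXiv:2302.13675.
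19. J. Piribauer, O. Sankur, C. Baier. The variance-penalized stochastic shortest path problem. ICALP 2022. arXiv:2204.12280.
20. M. Randour, J.-F. Raskin, O. Sankur. Percentile queries in multi-dimensional Markov decision processes. *Formal Methods in System Design* 50, 2017.
21. M. Sipser. *Introduction to the Theory of Computation*, 3rd edition, Section 5.2. Cengage, 2013.
22. A. Tiwari. Termination of linear programs. CAV 2004.
23. D. Yarotsky. Error bounds for approximations with deep ReLU networks. *Neural Networks* 94, 2017.
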